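\documentclass[a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Dfn}[1]{\emph{#1}}
\newcommand{\B}{\mathcal B}
\newcommand{\HH}{\mathbb H}
\newcommand{\Lap}{\mathscr L}

\title{Hausdorff Dimension of Limit Roots for Lorentzian Coxeter Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The \emph{limit roots} of a Lorentzian Coxeter system of rank $n$ form a compact subset of a sphere of dimension $d=n-2$. We prove that the supremum of their Hausdorff dimension, over all systems of rank $n$, is $d/2+o(1)$. More generally, every discrete reflection group of the hyperbolic space of dimension $d+1$ has critical exponent at most $d/2+O(\log\log d/\log d)$, whatever the number of its generators. This is an asymptotically exact strengthening of the theorem of Vinberg, Prokhorov and Khovanskii that such groups are not lattices in high dimension. It also gives the asymptotically optimal form of the theorem of Phillips and Sarnak on classical Schottky groups.
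\end{abstract}

\maketitle

\section{Introduction}

A Coxeter system $(W,S)$ of rank $n$ acts by reflections on an $n$-dimensional real vector space, preserving the bilinear form given by a matrix $B$. The geometric Coxeter system $(W,S)_B$ is \emph{Lorentzian} if $B$ has signature $(n-1,1)$. In this case $W$ is a discrete reflection group of a hyperbolic space. The boundary of this space is the projective light cone, a sphere of dimension $d=n-2$.

The directions of the roots accumulate on this sphere. Their accumulation points are the \emph{limit roots}, and form a set $E_\Phi$ which is usually a fractal \cite{HLR14,DHR16}. Hohlweg, Pr\'eaux and Ripoll identified $E_\Phi$ with the limit set of $W$ \cite{HPR13}. Chen and Labb\'e showed that it is the set of light-like limit directions, and the closure of the light-like eigendirections of the elements of infinite order \cite{CL14}. In small rank, $E_\Phi$ can be large. It may be the residual set of a ball packing \cite{Max82}, and it is the whole sphere when the chamber has finite volume.

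A central phenomenon of the theory is that reflection groups cannot be lattices in high dimension. Compact hyperbolic Coxeter polytopes have dimension at most $29$ by a theorem of Vinberg \cite{Vin84}, and those of finite volume have dimension at most $995$ by a theorem of Prokhorov and Khovanskii \cite{Pro87,Kho86}. Guo and Zheng recently lowered the second bound to $81$ \cite{GZ26}, see also the work of Kolpakov \cite{Kol26a,Kol26b}. These results do not say how far a reflection group must be from a lattice. The natural measure for this is the \emph{critical exponent} $\delta$, which for a finitely generated non-elementary reflection group is the Hausdorff dimension of the limit set. When the walls are pairwise disjoint, $\delta$ is bounded away from $d$. This was proved by Phillips and Sarnak for $d\ge3$ \cite{PS85}, and by Doyle for $d=2$ \cite{Doy88}. For general reflection groups we know of no earlier uniform bound below $d$, in any dimension.

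Our first main result determines the largest possible dimension, up to an error that tends to zero.

\begin{theorem}\label{thm:main1}
Let $D_n$ be the supremum of the Hausdorff dimension of $E_\Phi$ over all Lorentzian Coxeter systems of rank $n$. As $n\to\infty$,
\[
\frac{n-2}{2}<D_n\le\frac{n-2}{2}+O\Big(\frac{\log\log n}{\log n}\Big).
\]
\end{theorem}

The upper bound does not require the simple roots to be linearly independent, or even finite in number. It is a special case of our second main result.

\begin{theorem}\label{thm:main2}
There is an integer $d_0$ with the following property. If $d\ge d_0$, then every discrete group $W$ generated by reflections of the hyperbolic space of dimension $d+1$ satisfies
\[
\delta(W)\le\frac d2+10^4\,\frac{\log\log d}{\log d}.
\]
\end{theorem}

In particular, $\delta(W)\le d/2+C$ in all dimensions, for an absolute constant $C$. In spectral terms, the Neumann spectrum of every Coxeter polyhedron starts within $o(1)$ of $d^2/4$, the bottom of the spectrum of hyperbolic space itself. The theorem is asymptotic: the value of $d_0$ given by the proof is very large, and we do not compute it. On the way we obtain the weaker bound $\delta(W)\le d/2+150\sqrt d$, which holds in every dimension.

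The proof does not use the face counting behind the dimension bounds above. Suppose that $\delta$ exceeds $d/2$ by too much, and choose a geodesic at random with the Bowen--Margulis measure. We show that, for a long time, this geodesic crosses only the mirrors of one virtually abelian subgroup. We then show that this subgroup is, with high probability, a function of a point of hyperbolic space that does not change under Brownian motion. This contradicts the fact that virtually abelian groups have critical exponent at most $d/2$.

The tools that we borrow are the Patterson--Sullivan theory \cite{Sul79,Sul84,Sul87}, McKean's inequality \cite{McK70}, the IMS localization formula \cite{Sim83}, and McMullen's gap for the spectra of Coxeter graphs \cite{McM02}. The last one yields a Margulis lemma for reflections that does not depend on the dimension. In fixed dimension, the Margulis lemma was applied to Coxeter polytopes by Fisher and Hurtado \cite{FH23} and by Raimbault \cite{Rai22}. The use of many exchangeable samples of a random measure is a familiar idea from the theory of spin glasses.

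Section~\ref{sec:groups} contains the background, the description of the mirrors near a point, and the bound $d/2+150\sqrt d$. In Section~\ref{sec:geodesic}, we study the mirrors along a random geodesic. In Section~\ref{sec:dimension}, we prove the two theorems, derive some consequences, and state open problems.

\section{Reflection groups of Lorentz spaces}\label{sec:groups}

\subsection{Roots and chambers}

Let $(V,\B)$ be a real vector space with a bilinear form of signature $(d+1,1)$, where $d\ge2$. The \Dfn{hyperbolic space} $\HH$ is one sheet of $\{x\in V\mid\B(x,x)=-1\}$, with $\cosh\operatorname{dist}(x,y)=-\B(x,y)$. Its boundary $\partial\HH$ is the set of light-like directions. Every $z\in\HH$ defines a Euclidean norm on $V$ by
\[
\|y\|_z^2=\B(y,y)+2\B(y,z)^2,
\]
and $|\B(y,y')|\le\|y\|_z\|y'\|_z$ for all $y,y'\in V$.

A \Dfn{reflection group} $W$ is a discrete group of isometries of $\HH$ generated by reflections. Its \Dfn{mirrors} are the fixed hyperplanes of its reflections, and its \Dfn{roots} are their unit normal vectors. For a root $\gamma$, the number $|\B(x,\gamma)|$ is the hyperbolic sine of the distance from $x$ to the mirror of $\gamma$.

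We refer to \cite{Vin85} for the following facts. The mirrors are locally finite and cut $\HH$ into closed \Dfn{chambers}, on which $W$ acts simply transitively. Fix a chamber
\[
P=\{x\in\HH\mid\B(x,\alpha_s)\le0\text{ for all }s\in S\},
\]
with one \Dfn{simple root} $\alpha_s$ for each facet. Then $(W,S)$ is a Coxeter system, and the folding map $\HH\to W\backslash\HH=P$ is $1$-Lipschitz. For $s\ne s'$, the number $\B(\alpha_s,\alpha_{s'})$ equals $-\cos(\pi/m_{ss'})$ if $m_{ss'}<\infty$, and is at most $-1$ otherwise. For $J\subseteq S$, the subgroup $W_J$ is a reflection group, whose chamber $P_J$ is defined by the inequalities indexed by $J$. The set $S$ is finite if $W$ is finitely generated.

\subsection{Limit roots and critical exponents}

The \Dfn{critical exponent} $\delta(\Gamma)$ of a discrete group $\Gamma$ is the infimum of the numbers $\beta>0$ such that $\sum_{g\in\Gamma}e^{-\beta\operatorname{dist}(x,gx)}$ converges. Let $\Lap=\operatorname{div}\nabla$ be the Laplacian, and let $\lambda_0(\Gamma)$ be the bottom of the spectrum of $-\Lap$ on $L^2(\Gamma\backslash\HH)$. It is the infimum of $\int|\nabla f|^2/\int f^2$ over compactly supported Lipschitz functions $f\ne0$ on $\Gamma\backslash\HH$. The next theorem collects the known results that we need.

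\begin{theorem}\label{thm:known}
Let $\Gamma$ be a discrete group of isometries of $\HH$, and let $\delta=\delta(\Gamma)$.
\begin{enumerate}
\item[(i)] We have $\lambda_0(\Gamma)=d^2/4-\max(0,\delta-d/2)^2$, by results of Elstrodt, Patterson and Sullivan \cite{Sul87}.
\item[(ii)] If $\Gamma$ is an increasing union of subgroups $\Gamma_i$, then $\delta=\sup_i\delta(\Gamma_i)$ \cite{Sul79}.
\item[(iii)] If $\Gamma$ is non-elementary and has a cusp of rank $d$, then $\delta>d/2$, by an argument of Beardon, see \cite{DOP00}.
\item[(iv)] If $\Gamma$ is non-elementary and geometrically finite, then its limit set has Hausdorff dimension~$\delta$, its Patterson--Sullivan measures have no atoms, and its Bowen--Margulis measure is finite \cite{Sul84}.
\end{enumerate}
\end{theorem}

The measures in (iv) are recalled in Section~\ref{ssec:random}. We use (i) and (iv) only for finitely generated groups, so torsion can be removed by Selberg's lemma. A finitely generated reflection group is geometrically finite, since $P$ has finitely many facets. For a Lorentzian Coxeter system, the limit set is $E_\Phi$ \cite[Theorem~1.1]{HPR13}.

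\subsection{Mirrors near a point}

Throughout the paper, the constants in $O(\cdot)$ are absolute.

\begin{definition}
A finite set $J\subseteq S$ is \Dfn{elementary} if every connected component of its Coxeter graph is of finite type, is of affine type, or has two vertices.
\end{definition}

Subsets of elementary sets are elementary.

\begin{lemma}\label{lem:elementary}
Let $J$ be elementary. Then
\begin{enumerate}
\item[(i)] $|J|\le2(d+1)$,
\item[(ii)] the roots of $W_J$ lie in a union of $O(d^2)$ two-dimensional subspaces of $V$,
\item[(iii)] $\lambda_0(A)\ge d^2/4$ for every subgroup $A$ of $W_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Delete one vertex from each component that is not of finite type. At least half of $J$ remains, and the remaining roots have a positive-definite Gram matrix.

(ii) A component with at most two vertices needs one plane. A component of finite type with $k\ge3$ vertices has $O(k^2)$ roots. For an affine component with $k$ vertices, the roots fall into $O(k^2)$ classes modulo the light-like line in their span, and each class lies in a plane. Now apply (i).

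(iii) If all components are of finite type, then $W_J$ fixes a point, and we let $b$ be the distance to this point. If a component consists of two roots with product less than $-1$, then $W_J$ preserves the geodesic in their span, and we let $b$ be the distance to this geodesic. Otherwise there is an affine component. A positive combination $y$ of its simple roots is light-like and fixed by $W_J$, and we let $b=\log|\B(\cdot,y)|$.

In each case $b$ is convex and $W_J$-invariant, and $|\nabla b|=1$. Its Laplacian is respectively $d\coth b$, $(d-1)\coth b+\tanh b$, or $d$, so $\Lap b\ge d$. As in \cite{McK70}, integration by parts on $A\backslash\HH$ gives
\[
d\int f^2\le\int f^2\Lap b=-2\int f\,\nabla f\cdot\nabla b\le2\|f\|_2\|\nabla f\|_2.\qedhere
\]
\end{proof}

The \Dfn{adjacency matrix} of a Coxeter graph has zero diagonal and off-diagonal entries $2\cos(\pi/m_{ss'})$.

\begin{proposition}[{\cite[Section~6]{McM02}}]\label{prop:mcmullen}
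A connected Coxeter graph with finitely many vertices, neither of finite nor of affine type, has a subgraph with at most $10$ vertices whose adjacency matrix has spectral radius at least $2.00659$.
\end{proposition}

Here an edge labelled $\infty$ counts as affine. The extremal graph is $E_{10}$. We deduce a Margulis lemma with a constant independent of $d$.

\begin{lemma}\label{lem:margulis}
Let $x\in P$ and $J=\{s\in S\mid|\B(x,\alpha_s)|\le1/56\}$. Then $J$ is elementary, and every root $\gamma$ with $|\B(x,\gamma)|\le1/56$ is a root of $W_J$.
\end{lemma}

\begin{proof}
Suppose that $J$ is not elementary. By Proposition~\ref{prop:mcmullen} and the Perron--Frobenius theorem, there are $K\subseteq J$ with $|K|\le10$ and $y=\sum_{s\in K}c_s\alpha_s$ with $c_s\ge0$ and $\sum c_s^2=1$, such that
\[
\B(y,y)\le1-2.00659/2<-1/304.
\]
The reverse Cauchy--Schwarz inequality gives $\B(x,y)^2>1/304$. But $\B(x,y)^2\le10/56^2<1/304$, a contradiction.

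The boundary of $U=\bigcup_{w\in W_J}wP$ is covered by translates of the facets of $P$ indexed by $S\setminus J$. As folding is $1$-Lipschitz, the closed ball of radius $\operatorname{arsinh}(1/56)$ around $x$ lies in the interior of~$U$. A mirror meeting this ball therefore separates two adjacent chambers of $U$, and its reflection belongs to $W_J$.
\end{proof}

Together with Lemma~\ref{lem:elementary}(ii), this gives the following statement, which is the only property of the mirrors used in Section~\ref{sec:geodesic}.

\begin{corollary}\label{cor:planes}
For every $x\in\HH$, the roots $\gamma$ with $|\B(x,\gamma)|\le1/56$ lie in a union of $O(d^2)$ two-dimensional subspaces of $V$.
\end{corollary}

\subsection{A first bound}

\begin{proposition}\label{prop:first}
Every reflection group satisfies $\delta(W)\le d/2+150\sqrt d$.
\end{proposition}

\begin{proof}
We may assume that $d\ge4$, since $\delta\le d$, and that $S$ is finite, by Theorem~\ref{thm:known}(ii). For $x\in P$, let $r_s(x)$ be the distance to the mirror of $\alpha_s$, and put
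\[
\tau_s=\frac\pi2\min(1,60r_s),\qquad\chi_J=\prod_{s\in J}\cos\tau_s\prod_{s\notin J}\sin\tau_s\quad(J\subseteq S).
\]
The vector $(\chi_J)_J$ is the tensor product of the unit vectors $(\cos\tau_s,\sin\tau_s)$. Hence $\sum_J\chi_J^2=1$ and, by Lemmas~\ref{lem:margulis} and~\ref{lem:elementary}(i),
\[
\sum_J|\nabla\chi_J|^2=\sum_s|\nabla\tau_s|^2\le2(d+1)(30\pi)^2\le150^2d.
\]
By Lemma~\ref{lem:margulis}, $\chi_J$ vanishes identically unless $J$ is elementary. It also vanishes on the facets indexed by $S\setminus J$. So if $f$ is a compactly supported Lipschitz function on $P$, then $\chi_Jf$ extends by zero to such a function on $P_J$. Expanding the squares, as in the IMS formula \cite{Sim83}, and applying Lemma~\ref{lem:elementary}(iii), we get
\[
\int_P|\nabla f|^2=\sum_J\int_P|\nabla(\chi_Jf)|^2-\int_Pf^2\sum_J|\nabla\chi_J|^2\ge\Big(\frac{d^2}4-150^2d\Big)\int_Pf^2.
\]
Theorem~\ref{thm:known}(i) concludes the proof.
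\end{proof}

\begin{remark}
If the walls of $P$ are pairwise disjoint, the same argument gives $\delta(W)<d/2+4.1$ in every dimension. Indeed, the sum $y$ of three distinct simple roots has $\B(y,y)\le-3$. So at most two walls are at distance less than $\operatorname{arsinh}(1/\sqrt3)=\frac12\log3$ from a point of $P$, and the error term can be taken to be $2(\pi/\log3)^2<4.1^2$.
\end{remark}

\section{Mirrors along a random geodesic}\label{sec:geodesic}

In this section and in Section~\ref{ssec:labels}, $d$ is larger than a suitable absolute constant, and $W$ is a finitely generated reflection group with $\delta=d/2+\eta$, where
\begin{equation}\label{eqn:assumption}
10^4\,\frac{\log\log d}{\log d}\le\eta\le150\sqrt d.
\end{equation}
Our aim is a contradiction. We fix the parameters
\[
\theta=d^{0.001},\qquad\omega=\frac{\max(1,\eta)}d,\qquad\rho=\frac1{200},\qquad t_0=0.05\log d,\qquad N=\lceil(\log d)^3\rceil.
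\]
Note that $1/d\le\omega\le150/\sqrt d$ and $3\rho<1/56$. An event is \Dfn{likely} if its probability is $1-O((\log d)^{-3})$.

\subsection{Random geodesics}\label{ssec:random}

Since $\delta>d/2$, the group $W$ is non-elementary. Its \Dfn{Patterson--Sullivan measures} form a $W$-equivariant family $(\mu_x)_{x\in\HH}$ of finite measures on $\partial\HH$ such that
\[
\frac{d\mu_y}{d\mu_x}(\xi)=\Big(\frac{\B(x,\xi)}{\B(y,\xi)}\Big)^\delta.
\]
Let $\varphi(x)$ be the total mass of $\mu_x$.

We integrate \Dfn{modulo $W$} in the following sense. Given a $W$-invariant measure on a space with an equivariant map to $\HH$, we integrate $W$-invariant functions over the preimage of $P$. All the maps that we use are defined at points that may have a finite stabilizer in $W$, and we weight by the inverse of its order. The result does not depend on the choice of the equivariant map. All events considered below are $W$-invariant.

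Given $x\in\HH$, we represent points of $\partial\HH$ by light-like vectors $\xi$ with $\B(x,\xi)=-1$. For two distinct points $\xi_1,\xi_2$, put
\begin{equation}\label{eqn:geodesic}
\kappa=-\frac{\B(\xi_1,\xi_2)}2,\qquad z(t)=\frac{e^t\xi_1+e^{-t}\xi_2}{2\sqrt\kappa}.
\end{equation}
Then $z(t)$ is the geodesic from $\xi_2$ to $\xi_1$, and $z=z(0)$ is its point nearest to $x$. We have
\begin{equation}\label{eqn:fermi}
x=(\cosh r)\,z+(\sinh r)\,u,\qquad\cosh r=\kappa^{-1/2},
\end{equation}
where $u$ is a unit vector in the $d$-dimensional Euclidean space $\{\xi_1,\xi_2\}^\perp$. Let $v=(z,\dot z)$ be the unit tangent vector at time $0$, and let $v(t)$ be its image under the geodesic flow. The component $\gamma_\perp$ of a root $\gamma$ in $\{\xi_1,\xi_2\}^\perp$ satisfies, for every $t$,
\begin{equation}\label{eqn:perp}
|\gamma_\perp|^2=1+\B(z(t),\gamma)^2-\B(\dot z(t),\gamma)^2\le1+\B(z(t),\gamma)^2.
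\end{equation}

The measure $d\nu=\kappa^{-\delta}d\mu_x(\xi_1)\,d\mu_x(\xi_2)$ does not depend on $x$. The \Dfn{Bowen--Margulis measure} is the measure $d\nu\,dt$ on unit tangent vectors, taken modulo $W$. It is invariant under the geodesic flow and under reversal.

\begin{lemma}\label{lem:law}
The measure $dx\,d\mu_x(\xi_1)\,d\mu_x(\xi_2)$ is finite modulo $W$. After normalization, $v$ is distributed according to the Bowen--Margulis measure. Given $v$, the vector $u$ is uniform on the unit sphere, and $\kappa$ is independent of $u$ with law $\mathrm{Beta}(\eta,d/2)$. Moreover,
\[
\Pr(\kappa<\omega/\theta)=O((\log d)^{-9}),\qquad\Pr\big(\kappa>\omega\theta\ \text{ or }\ \kappa<e^{-(\log d)^3}\big)=O(d^{-10}).
\]
\end{lemma}

\begin{proof}
In the coordinates \eqref{eqn:fermi}, the measure is
\[
\kappa^\delta\,d\nu\,dx=(\cosh r)^{1-2\delta}(\sinh r)^{d-1}\,dr\,du\,d\nu\,dt=\tfrac12\kappa^{\eta-1}(1-\kappa)^{d/2-1}\,d\kappa\,du\,d\nu\,dt.
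\]
With Theorem~\ref{thm:known}(iv), this proves all but the two estimates.

Write $\kappa=X/(X+Y)$, where $X$ and $Y$ are independent Gamma variables of shapes $\eta$ and $d/2$. Outside an event of exponentially small probability, $d/4\le X+Y\le d$. Put $m=\max(1,\eta)$. For $y>0$,
\[
\Pr(X\le ym)\le\frac{(ym)^\eta}{\Gamma(\eta+1)}\le2(ey)^\eta,\qquad\Pr(X\ge ym)\le2^\eta e^{-ym/2}.
\]
Apply the first inequality with $y=1/\theta$ and with $y=de^{-(\log d)^3}$, apply the second with $y=\theta/4$, and use \eqref{eqn:assumption}.
\end{proof}

From now on the measures are normalized so that $\int_P\varphi^2=1$. A \Dfn{sample} consists of a random point $x\in P$ with density $\varphi^2$, and of points $\xi_1,\dots,\xi_N$ which, given $x$, are independent with law $\mu_x/\varphi(x)$. Lemma~\ref{lem:law} applies to each triple $(x,\xi_j,\xi_k)$ with $j\ne k$. We denote the corresponding objects by $\kappa_{jk}$, $z_{jk}$ and $v_{jk}$, and omit the indices when $(j,k)=(1,2)$.

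\subsection{Two concentration estimates}

The first estimate concerns the mirrors near the geodesic.

\begin{lemma}\label{lem:neargeodesic}
With probability $1-O(d^{-10})$, every root $\gamma$ with $|\B(z(0),\gamma)|\le\rho$ or $|\B(z(t_0),\gamma)|\le\rho$ satisfies
\[
|\B(\xi_1+\xi_2-2\kappa x,\gamma)|\le4\theta\sqrt{\omega/d}.
\]
\end{lemma}

\begin{proof}
Condition on $v$. By Corollary~\ref{cor:planes}, the vectors $\gamma_\perp$ in question lie in $O(d^2)$ fixed planes. The projection of $u$ to a fixed plane has length more than $\sqrt{\theta/d}$ with probability $(1-\theta/d)^{(d-2)/2}$. So with probability $1-O(d^{-10})$ we have $\kappa\le\omega\theta$ and, by \eqref{eqn:perp}, $|\B(u,\gamma)|\le2\sqrt{\theta/d}$ for all these roots. Finally, $\xi_1+\xi_2-2\kappa x=-2\kappa(\sinh r)u$ and $\kappa\sinh r\le\sqrt\kappa$.
\end{proof}

The second estimate concerns the mirrors near $x$. These are not determined by $v$, and there are too many candidates for a direct union bound. Instead, we compare two neighborhoods of each mirror.

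\begin{lemma}\label{lem:nearpoint}
With probability $1-O(d^{-10})$, every root $\gamma$ with $|\B(x,\gamma)|\le\rho$ satisfies
\[
|\B(\xi_1+\xi_2,\gamma)|\le4\theta\omega.
\]
\end{lemma}

\begin{proof}
Condition on $v$ and $\kappa$. By Lemma~\ref{lem:law}, we may assume that $e^{-(\log d)^3}\le\kappa\le\omega\theta$. Let $R$ be the set of roots such that
\[
(\cosh r)\,|\B(z,\gamma)|\ge1+\frac\theta{d\kappa}.
\]
Since $\xi_1+\xi_2=2\kappa(\cosh r)z$, a root outside $R$ has $|\B(\xi_1+\xi_2,\gamma)|\le2\kappa+2\theta/d\le4\theta\omega$. It remains to bound the probability that $|\B(x,\gamma)|\le\rho$ for some $\gamma\in R$.

Fix $\gamma\in R$, with its sign chosen so that $h=\B(z,\gamma)>0$. We claim that
\begin{equation}\label{eqn:growth}
\Pr(|\B(x,\gamma)|\le2\rho)\le e^{-\rho\theta/3}\Pr(|\B(x,\gamma)|\le3\rho).
\end{equation}
If $\gamma_\perp=0$, the left side is zero. Otherwise $a=\B(x,\gamma)$ has a density $g(a)$ proportional to $\max(0,\sigma^2-y^2)^{(d-3)/2}$, where $\sigma=|\gamma_\perp|\sinh r$ and $y=h\cosh r-a$. For $|a|\le3\rho$ we have $y\ge\theta/(d\kappa)$, and \eqref{eqn:perp} gives
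\[
\sigma^2-y^2\le(1+h^2)\sinh^2r-(h\cosh r-a)^2=(1+a^2)\sinh^2r-(h-a\cosh r)^2\le\frac2\kappa.
\]
So $g$ is non-decreasing on $[-3\rho,3\rho]$, and wherever it is positive,
\[
(\log g)'(a)=\frac{(d-3)y}{\sigma^2-y^2}\ge\frac\theta3.
\]
Thus $g(a)\le e^{-\rho\theta/3}g(a+\rho)$ for $|a|\le2\rho$, which proves \eqref{eqn:growth}.

Let $R'$ be a maximal subset of $R$ whose elements are at mutual distance at least $\rho e^{-r}$ for the norm $\|\cdot\|_z$. We have $\|x\|_z\le e^r$. Hence, if $|\B(x,\gamma)|\le\rho$ for some $\gamma\in R$, then $|\B(x,\gamma')|\le2\rho$ for some $\gamma'\in R'$. By \eqref{eqn:growth}, the probability of this event is at most $e^{-\rho\theta/3}$ times the expected number of roots $\gamma\in R'$ with $|\B(x,\gamma)|\le3\rho$.

For each $x$, these roots lie in $O(d^2)$ planes by Corollary~\ref{cor:planes}. Their mirrors are within distance $r+1$ of $z$, so $\|\gamma\|_z\le e^{r+1}$, and each plane contains $O(e^{4r})$ of them. Since $e^{2r}\le4/\kappa$, the probability is
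\[
O\big(d^2e^{2(\log d)^3}e^{-\rho\theta/3}\big)=O(d^{-10}).\qedhere
\]
\end{proof}

\subsection{Levels of mirrors}

\begin{definition}
The \Dfn{level} of a root $\gamma$, or of its mirror, at a unit tangent vector $v=(z,\dot z)$ is
\[
\ell_\gamma(v)=|\B(z,\gamma)|+|\B(\dot z,\gamma)|.
\]
\end{definition}

A mirror of small level is close to $z$ and almost contains the direction of $v$. If we write $\B(z(t),\gamma)=pe^t+qe^{-t}$, then
\begin{equation}\label{eqn:level}
\ell_\gamma(v(t))=2\max(|p|e^t,|q|e^{-t}).
\end{equation}
In particular, the level changes by a factor at most $e^{|t|}$ in time $t$. We first show that the geodesic crosses mirrors only at small angles.

\begin{lemma}\label{lem:crossing}
It is likely that, for all $|t|\le\log d$, every mirror containing $z(t)$ has level less than $d^{-0.24}$ at $v(t)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:nearpoint} to the pairs $(1,3)$ and $(2,3)$, and subtract. With probability $1-O(d^{-10})$, every root satisfies
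\begin{equation}\label{eqn:difference}
|\B(x,\gamma)|\le\rho\quad\Longrightarrow\quad|\B(\xi_1-\xi_2,\gamma)|\le8\theta\omega.
\end{equation}

Let $E$ be the set of vectors $v$ for which some root $\gamma$ has $|\B(z,\gamma)|\le1/d$ and $|\B(\dot z,\gamma)|\ge d^{-0.24}$. Condition on $v\in E$ and fix such a root. Since $|\gamma_\perp|\le2$, with probability at least $1/(4d)$ we have both $|\B(u,\gamma)|\le1/d$ and $\kappa\ge\omega/\theta$. In that case
\[
|\B(x,\gamma)|\le\frac{2\cosh r}d\le2\sqrt{\theta/d}\le\rho,\qquad|\B(\xi_1-\xi_2,\gamma)|=2\sqrt\kappa\,|\B(\dot z,\gamma)|\ge2\sqrt{\omega/\theta}\;d^{-0.24}.
\]
As $\sqrt\omega\le13d^{-1/4}$, this violates \eqref{eqn:difference}. Therefore $\Pr(v\in E)=O(d^{-9})$.

Suppose that a mirror contains $z(t)$ and has level at least $d^{-0.24}$ at $v(t)$. This level is at most $1$, so $v(t')\in E$ whenever $|t'-t|\le1/(2d)$. By invariance under the flow, the expected length of $\{t'\mid|t'|\le\log d+1,\ v(t')\in E\}$ is $O(d^{-9}\log d)$. Markov's inequality finishes the proof.
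\end{proof}

A root is \Dfn{balanced} at $v$ if $d^{-0.01}|q|\le|p|\le d^{0.01}|q|$ in \eqref{eqn:level}. This means that its level is minimal at a time close to $0$. The next lemma is the key step. The point of its proof is that all mirrors of small level satisfy the same linear equations, so that their number plays no role.

\begin{lemma}\label{lem:balanced}
It is likely that every root with $d^{-0.2}\le\ell_\gamma(v)\le d^{-0.1}$ is balanced at $v$.
\end{lemma}

\begin{proof}
Take a sample. Put $c_{jk}=\kappa_{jk}/\omega$ and, for a root $\gamma$,
\[
a=\sqrt\omega\,\B(x,\gamma),\qquad b_j=\B(\xi_j,\gamma)/\sqrt\omega.
\]
By \eqref{eqn:geodesic},
\begin{equation}\label{eqn:heights}
\B(z_{jk}(t),\gamma)=\frac{e^tb_j+e^{-t}b_k}{2\sqrt{c_{jk}}},\qquad\ell_\gamma(v_{jk})=\frac{\max(|b_j|,|b_k|)}{\sqrt{c_{jk}}}.
\end{equation}
Let $G$ be the event that, for all $j\ne k$, we have $1/\theta\le c_{jk}\le\theta$ and the conclusion of Lemma~\ref{lem:neargeodesic} holds for the pair $(j,k)$. That conclusion reads
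\begin{equation}\label{eqn:relation}
|b_j+b_k-2c_{jk}a|\le4\theta d^{-1/2}\quad\text{if }|\B(z_{jk}(t),\gamma)|\le\rho\text{ for }t=0\text{ or }t=t_0.
\end{equation}
The event $G$ is invariant under permutations of the indices. It is likely, as its complement has probability $O(N^2(\log d)^{-9})$. We now work on $G$.

Call a root \emph{flat} if $|a|\ge d^{-0.21}$ and $|b_k|\le d^{-0.09}$ for all $k$. The second condition alone implies, by \eqref{eqn:heights}, that \eqref{eqn:relation} applies to all pairs. For distinct $j,k,l$, we then get
\begin{equation}\label{eqn:solve}
b_j=(c_{jk}+c_{jl}-c_{kl})\,a+O(\theta d^{-1/2}).
\end{equation}

\emph{Step 1: a root with $d^{-0.2}\le\ell_\gamma(v_{12})\le d^{-0.1}$ is flat.}
Let $M=\max(|b_1|,|b_2|)$, so that $d^{-0.2}/\theta\le M\le\theta d^{-0.1}$. Relation \eqref{eqn:relation} for the pair $(1,2)$ gives $|a|=O(\theta^2d^{-0.1})$. For $k\ge3$ and $z=z_{12}$, we have $\|\gamma\|_z\le2$ and
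\[
\|\xi_k\|_z=\sqrt2\,|\B(\xi_k,z)|=\sqrt2\,\frac{\kappa_{1k}+\kappa_{2k}}{\sqrt{\kappa_{12}}}=O(\theta^2\sqrt\omega).
\]
Hence $|b_k|=O(\theta^2)$, and \eqref{eqn:heights} gives $|\B(z_{1k}(t_0),\gamma)|=O(\theta^3d^{-0.05})$. So \eqref{eqn:relation} applies to the pair $(1,k)$, and improves the bound to $|b_k|=O(\theta^3d^{-0.1})$. Thus all $|b_k|$ are at most $d^{-0.09}$. Now \eqref{eqn:solve} yields
\begin{equation}\label{eqn:lowera}
M\le3\theta|a|,
\end{equation}
and therefore $|a|\ge d^{-0.21}$.

\emph{Step 2: at most one index is exceptional.}
Here $j$ is called \emph{exceptional} if some flat root has $|b_j/a|\le1/(2\theta)$. In that case, dividing \eqref{eqn:solve} by $a$ gives
\[
c_{jk}+c_{jl}-c_{kl}\le\frac1{2\theta}+O(d^{-0.28})
\]
for all distinct $k,l\ne j$. This inequality no longer involves the root. If $k$ is exceptional too, we add the inequality with $j$ and $k$ exchanged, and obtain $2c_{jk}\le1/\theta+O(d^{-0.28})$. This contradicts $c_{jk}\ge1/\theta$.

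\emph{Step 3: conclusion.}
By Step 2 and symmetry, the probability that $G$ holds and one of the indices $1,2$ is exceptional is at most $2/N$. So it is likely that $G$ holds and neither is exceptional. Then every root as in Step~1 satisfies, by \eqref{eqn:lowera},
\[
\min(|b_1|,|b_2|)\ge\frac{|a|}{2\theta}\ge\frac M{6\theta^2}\ge d^{-0.01}M.
\]
By \eqref{eqn:heights}, it is balanced at $v_{12}$.
\end{proof}

A root cannot stay balanced for long, whereas the law of $v$ is invariant under the flow. This forces a gap among the levels.

\begin{lemma}\label{lem:gap}
It is likely that no root satisfies $d^{-0.2}\le\ell_\gamma(v)\le d^{-0.15}$.
\end{lemma}

\begin{proof}
Suppose that $\gamma$ is such a root. If $|p|\ge|q|$, then its level at $v(t_0)$ lies in $[d^{-0.15},d^{-0.1}]$, and $|p|e^{t_0}\ge d^{0.1}|q|e^{-t_0}$. So the conclusion of Lemma~\ref{lem:balanced} fails for $v(t_0)$. If $|p|\le|q|$, it fails for $v(-t_0)$. Both vectors have the same law as $v$ modulo $W$.
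\end{proof}

\begin{definition}
A unit tangent vector $v$ is \Dfn{stable} if, for all $|t|\le\log d$,
\begin{enumerate}
\item[(i)] no mirror has level in $[d^{-0.19},d^{-0.16}]$ at $v(t)$, and
\item[(ii)] every mirror containing $z(t)$ has level less than $d^{-0.19}$ at $v(t)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:stable}
It is likely that $v$ is stable.
\end{proposition}

\begin{proof}
For (i), apply Lemma~\ref{lem:gap} at the $201$ times $(i/100)\log d$, with $i$ an integer and $|i|\le100$. Between consecutive times, levels change by a factor at most $d^{0.01}$. For (ii), apply Lemma~\ref{lem:crossing}.
\end{proof}

\section{Hausdorff dimension of limit roots}\label{sec:dimension}

\subsection{Labels}\label{ssec:labels}

We keep the assumptions of Section~\ref{sec:geodesic}. A mirror is \Dfn{low} at $v=(z,\dot z)$ if its level is less than $d^{-0.17}$. Let $A(v)$ be the group generated by the reflections in the low mirrors. If all mirrors through $z$ are low, then the chambers containing $z$ lie in a single orbit of $A(v)$. We call this orbit the \Dfn{label} of $v$, and denote it by $L(v)$. An equality of labels is always understood to include that both are defined.

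Labels are $W$-equivariant and do not change when $v$ is reversed. Since $W$ acts freely on the chambers, the stabilizer of $L(v)$ is $A(v)$. By Lemmas~\ref{lem:margulis} and~\ref{lem:elementary}(iii),
\begin{equation}\label{eqn:tempered}
\lambda_0(A(v))\ge d^2/4.
\end{equation}

If $v$ is stable, then the set of low mirrors at $v(t)$ is constant for $|t|\le\log d$, and it contains every mirror that meets this segment of the geodesic. Therefore
\begin{equation}\label{eqn:constant}
L(v(t))=L(v)\quad\text{for }v\text{ stable and }|t|\le\log d.
\end{equation}

The next two lemmas say that the label hardly depends on the boundary points, and hardly depends on $x$.

\begin{lemma}\label{lem:resample}
For a sample, it is likely that $L(v_{12})=L(v_{34})$.
\end{lemma}

\begin{proof}
By symmetry and invariance under reversal, it suffices to compare $v_{12}$ with $v_{13}$. We may assume that both are stable, and that $\kappa_{12},\kappa_{13},\kappa_{23}$ lie in $[\omega/\theta,\omega\theta]$. Put $t_1=\frac12\log d$ and $t_2=t_1+\frac12\log(\kappa_{13}/\kappa_{12})$. By \eqref{eqn:constant}, we need only compare the labels of $w=v_{12}(t_1)$ and $w'=v_{13}(t_2)$.

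By \eqref{eqn:geodesic}, the base points of $w$ and $w'$ differ by
\[
y=e^{-t_1}\Big(\frac{\sqrt{\kappa_{12}}}{2\kappa_{13}}\,\xi_3-\frac1{2\sqrt{\kappa_{12}}}\,\xi_2\Big),
\]
and their velocities differ by $-y$. We have $\B(y,y)=e^{-2t_1}\kappa_{23}/\kappa_{13}\le\theta^2/d$. The product of $y$ with either base point is $\pm\B(y,y)/2$, so $y$ has Euclidean norm at most $2\theta/\sqrt d$ at both points. Hence, if a root has level at most $1$ at $w$ or at $w'$, its two levels differ by at most $8\theta/\sqrt d$. By condition~(i) of stability, $w$ and $w'$ have the same low mirrors.

It remains to show that a mirror meeting the segment between the two base points is low. Its root satisfies $|\B(z_{12}(t_1),\gamma)|\le2\theta/\sqrt d$. If it were not low at $w$, condition~(i) would give $|\B(\dot z_{12}(t_1),\gamma)|\ge d^{-0.16}/2$. Then the mirror would contain $z_{12}(t)$ for some $t$ with $|t-t_1|\le1$. By condition~(ii) it would be low at $v_{12}(t)$, and hence at $w$, a contradiction.
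\end{proof}

We now move the point $x$. Put
\[
T=\max(1,\eta)^{-2},\qquad\lambda=\delta(d-\delta)=d^2/4-\eta^2,
\]
and let $k(x,x')$ be the kernel of the heat operator $e^{T\Lap}$ on $\HH$. Consider, modulo $W$, the measure
\begin{equation}\label{eqn:coupling}
e^{\lambda T}k(x,x')\,dx\,dx'\,d\mu_{x'}(\xi_1)\,d\mu_x(\xi_2).
\end{equation}
Let $v$ and $v'$ be the vectors associated with the triples $(x,\xi_1,\xi_2)$ and $(x',\xi_1,\xi_2)$.

\begin{lemma}\label{lem:move}
The measure \eqref{eqn:coupling} is a probability measure, under which both triples have the law of Lemma~\ref{lem:law}. It is likely that $L(v)=L(v')$.
\end{lemma}

\begin{proof}
Fix $(x,\xi_1,\xi_2)$, with $\xi_1$ normalized at $x$, and put $Y=-\log|\B(x',\xi_1)|$. Then $e^Y$ is the height of $x'$ in an upper half-space model with $\xi_1$ at infinity and $x$ at height $1$. On functions of $Y$, the Laplacian acts as $\partial_Y^2-d\,\partial_Y$. So under $k(x,x')\,dx'$, the variable $Y$ is Gaussian with mean $-dT$ and variance $2T$.

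Since $d\mu_{x'}(\xi_1)=e^{\delta Y}d\mu_x(\xi_1)$, the conditional measure of $x'$ in \eqref{eqn:coupling} is $e^{\lambda T+\delta Y}k(x,x')\,dx'$. It has mass $1$, and under it $Y$ is Gaussian with mean $2\eta T\le2$ and variance $2T\le2$. This identifies the law of the first triple. The law of the second follows by symmetry.

Both $v$ and $v'$ are tangent to the geodesic from $\xi_2$ to $\xi_1$, so $v'=v(t)$ for some $t$. Let $\kappa'$ be the value of $\kappa$ for the second triple. Equations \eqref{eqn:geodesic} and \eqref{eqn:fermi} give $e^{-Y}=e^{-t}\sqrt{\kappa/\kappa'}$. It is likely that $\kappa,\kappa'\in[\omega/\theta,\omega\theta]$, that $|Y|\le\frac12\log d$, and that $v$ is stable. Then $|t|\le\log d$, and \eqref{eqn:constant} applies.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Suppose that the bound fails for a reflection group $W$ with $d$ large. By Theorem~\ref{thm:known}(ii), we may assume that $W$ is finitely generated. Then \eqref{eqn:assumption} holds, by Proposition~\ref{prop:first}.

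Draw $(x,x',\xi_1,\xi_2)$ according to \eqref{eqn:coupling}. Then draw, independently, $\xi_3,\xi_4$ with law $\mu_x/\varphi(x)$ and $\xi_5,\xi_6$ with law $\mu_{x'}/\varphi(x')$. Let $\Pi$ be the probability that the vectors associated with $(x,\xi_3,\xi_4)$ and $(x',\xi_5,\xi_6)$ have the same label. By Lemma~\ref{lem:move}, and by Lemma~\ref{lem:resample} applied at $x$ and at $x'$,
\begin{equation}\label{eqn:lowerPi}
\Pi\ge1-O((\log d)^{-3}).
\end{equation}

We now bound $\Pi$ from above. For a label $L$ and a point $x\in\HH$, let $p_L(x)$ be the probability that two independent points with law $\mu_x/\varphi(x)$ produce the label $L$. Put $\psi_L=\varphi\,p_L$. There are countably many labels, and we have $\psi_{wL}(wx)=\psi_L(x)$ and $\sum_L\psi_L^2\le\varphi^2$. The pair $(x,x')$ has density $e^{\lambda T}k(x,x')\varphi(x)\varphi(x')$, so
\[
\Pi=e^{\lambda T}\int_P\sum_L\psi_L\cdot e^{T\Lap}\psi_L=e^{\lambda T}\sum_{L\bmod W}\int_{A_L\backslash\HH}\psi_L\cdot e^{T\Lap}\psi_L,
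\]
where $A_L$ is the stabilizer of $L$. By \eqref{eqn:tempered}, the heat operator has norm at most $e^{-d^2T/4}$ on $L^2(A_L\backslash\HH)$. Therefore
\[
\Pi\le e^{-\eta^2T}\sum_{L\bmod W}\int_{A_L\backslash\HH}\psi_L^2=e^{-\eta^2T}\int_P\sum_L\psi_L^2\le e^{-\eta^2T}.
\]
By \eqref{eqn:assumption}, we have $\eta^2T=\min(1,\eta)^2\ge(\log d)^{-2}$. This contradicts \eqref{eqn:lowerPi} for large $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Let $d=n-2$. For a Lorentzian Coxeter system of rank $n$, the set $E_\Phi$ is the limit set of a finitely generated reflection group of $\HH$. By Theorem~\ref{thm:known}(iv), it is finite or has Hausdorff dimension $\delta(W)$. So the upper bound follows from Theorem~\ref{thm:main2}.

For the lower bound, attach one pendant vertex to the affine graph $\widetilde A_d$, which is a cycle with $d+1$ vertices. On the span of the cycle, the form is positive semi-definite with a one-dimensional radical, and this radical is not orthogonal to the new root. So the system is Lorentzian of rank $n$. The group is non-elementary and has a cusp of rank $d$, hence $\delta(W)>d/2$ by Theorem~\ref{thm:known}(iii).
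\end{proof}

\subsection{Schottky groups, packings and lattices}

A \Dfn{classical Schottky group} has a fundamental polyhedron bounded by finitely many hyperplanes with disjoint closures, which are paired by its generators.

\begin{corollary}
The bound of Theorem~\ref{thm:main2} holds for every discrete group $\Gamma$ that has a finite-sided Coxeter polyhedron as fundamental polyhedron. The supremum of $\delta(\Gamma)$ over all classical Schottky groups of $\HH$ is $d/2+o(1)$.
\end{corollary}

\begin{proof}
Let $W$ be the reflection group of the polyhedron. Restricting test functions to the polyhedron, as in \cite{PS85}, gives $\lambda_0(\Gamma)\ge\lambda_0(W)$. The upper bounds follow from Theorem~\ref{thm:known}(i).

For the lower bound, let $W$ be generated by the inversions in the spheres of radius $1/3$ centered at the points of $\mathbb Z^d$. Passing to a normal subgroup with amenable quotient does not change the critical exponent of a non-elementary group \cite{Rob05}. So $\delta(W)=\delta(W\rtimes\mathbb Z^d)>d/2$, by Theorem~\ref{thm:known}(iii). By Theorem~\ref{thm:known}(ii), finitely many of the inversions already generate a group with $\delta>d/2$. Its orientation-preserving subgroup is a classical Schottky group.
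\end{proof}

For the next statement, the explicit bound of Proposition~\ref{prop:first} is enough.

\begin{corollary}
Let $d\ge10^5$.
\begin{enumerate}
\item[(i)] The limit set of a finitely generated reflection group contains no sphere of dimension $d-1$. In particular, it is not the residual set of a ball packing.
\item[(ii)] If $\Gamma$ is a lattice of $\HH$, and $W$ is generated by the reflections in $\Gamma$, then $\Gamma/W$ is not amenable.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $\delta(W)\le d/2+150\sqrt d<d-1$. Part (i) follows from Theorem~\ref{thm:known}(iv). If $\Gamma/W$ were amenable, then $\delta(W)=\delta(\Gamma)=d$ by \cite{Rob05}.
\end{proof}

\subsection{Open problems on the dimension of limit roots}

Let $\eta_d$ be the supremum of $\delta(W)-d/2$ over all reflection groups of the hyperbolic space of dimension $d+1$. We have shown that $\eta_d$ is positive and tends to zero. The rate given by our proof is probably far from the truth.

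\begin{problem}
Does $\eta_d$ decay exponentially? What is the smallest $d$ such that $\eta_d<d/2$?
\end{problem}

By Theorem~\ref{thm:main2}, the sequence $\eta_d$ attains a maximum. The reflection group of the even unimodular lattice of signature $(25,1)$ is normal in a lattice, with virtually abelian quotient \cite{Con83}. So its critical exponent is $24$, and $\eta_{24}=12$.

\begin{conjecture}
Every reflection group satisfies $\delta(W)\le d/2+12$.
\end{conjecture}

Finally, limit roots are defined for bilinear forms of any signature, whereas Lemma~\ref{lem:margulis} depends on the reverse Cauchy--Schwarz inequality.

\begin{problem}
Determine the largest Hausdorff dimension of $E_\Phi$ for Coxeter systems of signature $(n-q,q)$, when $q\ge2$ is fixed and $n$ tends to infinity.
\end{problem}

\end{document}
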